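\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\TT{\mathbb{T}}
\newcommand\cA{\mathcal{A}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\e{\varepsilon}
\newcommand\p{\partial}
\newcommand\jt{\langle t\rangle}

\begin{document}

\title[Inviscid damping without symmetry]{Inviscid damping without symmetry and non-compact orbits of two-dimensional perfect fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct solutions of the two-dimensional Euler equations which mix their vorticity and converge to a stationary flow with no symmetry. The limit can be any flow of constant vorticity whose streamlines do not have locally constant period, in any bounded smooth planar domain with any Riemannian metric. The convergence has the rates predicted by Orr for the Couette flow.

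As a consequence, vorticity orbits which are not precompact in $L^2$ exist on every multiply connected compact surface of genus zero. For these surfaces this solves a problem of Khesin, Misio\l ek and Shnirelman.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The velocity of a perfect fluid filling a compact surface $M$ obeys the Euler equations
\begin{equation}\label{Euler}
\p_tu+\nabla_uu=-\nabla P,\qquad \operatorname{div}u=0,\qquad u\ \text{tangent to}\ \p M .
\end{equation}
The vorticity $\omega=\operatorname{curl}u$ is transported, so its $L^2$ norm is constant. Part of this norm may nevertheless escape to small scales as $t\to\infty$, while the velocity converges. This is called inviscid damping. Orr \cite{Orr} found it for the linearization at the Couette flow, with the rate $t^{-1}$ along the streamlines and $t^{-2}$ across them.

For the nonlinear equations it was established by Bedrossian and Masmoudi \cite{BM} near the Couette flow, by Ionescu and Jia \cite{IJ1} and Masmoudi and Zhao \cite{MZ} near monotone shear flows, and in \cite{IJ2} near a point vortex. In these works the limit is invariant under translations or rotations, and the proofs rest on Fourier analysis in the invariant direction. The data are of Gevrey class, because of the resonances known as echoes (cf.\ \cite{DM}).

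The conjectures of \v Sver\'ak and Shnirelman predict that such a loss of compactness is generic in every domain (see \cite{DE}, \cite{El} and the recent account in \cite{EFN}). Without symmetry, however, the available results concern the growth of strong norms (\cite{DEJ}, \cite{AS}), which is compatible with compactness in $L^2$. Khesin, Misio\l ek and Shnirelman ask in \cite[Problem 13]{KMS} for a proof that, on every compact analytic surface, not all flows are ``generalized minimal flows''. In other words, at least one vorticity orbit should fail to be precompact in $L^2$.

Here we show that nonlinear inviscid damping does not require any symmetry. We take a planar domain with an arbitrary metric, a flow $\bar u$ of constant vorticity, and an annulus of closed streamlines with non-degenerate period. We construct solutions which converge to $\bar u$ at Orr's rates and whose vorticity is asymptotically a passive scalar. Its profile can be any small smooth function supported in the annulus with zero averages on the streamlines, up to an arbitrarily small relative error (Theorem~\ref{main}). To our knowledge these are the first solutions which mix and converge to a stationary flow without continuous symmetry. The problem of \cite{KMS} follows for all multiply connected surfaces of genus zero, and for all discs except the isochronous ones (Corollary~\ref{noncompact}). We do not treat the other surfaces, and we do not claim that $\bar u$ is asymptotically stable.

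We solve the equations backward from infinity, as Caglioti and Maffei \cite{CM} did for Landau damping with analytic data. Fourier analysis is replaced by commuting vector fields, a method due to Klainerman \cite{Kl} and used for linear damping in \cite{WZZ}. Echoes are removed by exploiting the least action principle of Arnold \cite{Ar} and Brenier \cite{Br}, which poses the equations as a problem with two endpoints. Its second variation is positive at flows of constant vorticity (see \cite{DMSY} on the absence of conjugate points). We show by a Hardy inequality that the positivity survives, uniformly in time, in the presence of a small mixing vorticity. So we do not fix the final profile exactly: we couple it to a time integral along the trajectories, and solve the resulting problem by degree theory.

\section{Scattering flows}\label{S2}

Let $M$ be the closure of a bounded connected smooth domain of $\RR^2$, endowed with any smooth Riemannian metric $g$. We write $dx$ for the area. Let $\psi=Gq$ be the solution of $\Delta\psi=q$ which vanishes on the outer boundary and is constant, with zero flux, on each other boundary component. Then $-\int qGq\,dx=\|\nabla Gq\|_{L^2}^2$. In the interior $G$ is a pseudodifferential operator of order $-2$, and its kernel is smooth off the diagonal.

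We fix a smooth divergence free field $\bar u$, tangent to $\p M$, with constant vorticity $\bar\omega$. It is a stationary solution, and $u=\bar u+\nabla^\perp Gq$ solves \eqref{Euler} if and only if $\p_tq+u\cdot\nabla q=0$.

\begin{definition}
A \emph{twisting annulus} for $\bar u$ is an open subset $\cA$ of the interior of $M$ with coordinates $(\theta,z)\in\TT\times I$, where $\TT=\RR/2\pi\mathbb Z$ and $I$ is an interval, in which $\bar u=e^z\p_\theta$.
\end{definition}

A closed streamline lies in such an annulus as soon as the derivative of the period with respect to the stream function does not vanish there: $\theta$ is the angle variable and $e^z$ the frequency. Since $\bar u$ is divergence free, $dx=m(z)\,d\theta\,dz$. We orient $M$ so that
$$
\nabla^\perp f\cdot\nabla h=\{f,h\}:=m^{-1}(f_\theta h_z-f_zh_\theta).
$$
The metric coefficients depend on $\theta$ in general. For a function $f$ on $\cA$, we denote by $\overline f$ its average in $\theta$. We put $\jt=1+t$.

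\begin{definition}
Let $Q$ be continuous with compact support in $\cA$ and $\overline Q=0$. A solution $u=\bar u+\nabla^\perp Gq$ on $[0,\infty)$ is a \emph{scattering flow with profile $Q$} if $q(t)-Q(\theta-te^z,z)\to0$ uniformly as $t\to\infty$.
\end{definition}

\begin{remark}\label{RL}
By the Riemann--Lebesgue lemma $q(t)$ then tends weakly to $0$, whereas $\|q(t)\|_{L^2}=\|Q\|_{L^2}$. If $Q\ne0$, the vorticity orbit is not precompact in $L^2$.
\end{remark}

From now on we fix $Q_*\in C_c^\infty(\cA)$ with $\overline{Q_*}=0$, an even integer $N\ge60$, and $n=N/2+5$. We choose compact annuli $\cA_i=\TT\times I_i\subset\cA$, $0\le i\le3$, each in the interior of the next, with $Q_*$ supported in the interior of $\cA_0$. For $i=1,2$, let $\rho_i(z)\in[0,1]$ be smooth, equal to $1$ near $\cA_{i-1}$ and supported in the interior of $\cA_i$. Negative Sobolev norms are those of $\TT\times\RR$. The norm $\|\cdot\|$ is that of $L^2([0,\infty)\times\cA_3)$.

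We use the commuting vector fields and the operator
$$
Z_1=\p_\theta,\qquad Z_2=\p_z-t\p_t,\qquad \Lambda=(1-Z_1^2-Z_2^2)^{N/2}.
$$
In the coordinates $(p,\theta,z)$, $p=te^z$, the $Z_i$ are the last two coordinate derivatives. They commute with $e^{-z}\p_t+\p_\theta$ and with the derivatives $\p_\theta,\p_z$ at fixed $t$. On $\cA_3$, for $f$ supported in $\cA_2$,
\begin{equation}\label{comm}
Z^aGf=GZ^af+\sum_{|b|<|a|}G_{ab}Z^bf ,
\end{equation}
where the $G_{ab}$, being commutators of $G$ with $\p_\theta,\p_z$, have order $-2$.

We say that $f\in\cO(s)$, to order $k$ and with constant $\nu$, if $|Z^af|\le C\nu t^{-s}$ on $[1,\infty)\times\cA_3$ for $|a|\le k$. The class $\cO_i(s)$ consists of the sums $\sum_{j\le i}\p_z^jf_j$ with $f_j\in\cO(s)$.

\begin{lemma}\label{calc}
\begin{itemize}
\item[(i)] These classes are preserved by multiplication by smooth functions of $(\theta,z)$, by averaging in $\theta$, and by $\p_\theta^{-1}$ on functions of zero average. The operator $\int_t^\infty$ maps $\cO(3)$ to $\cO(2)$.
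\item[(ii)] With a loss of one order, $\p_\theta$ preserves them and $\p_t$ maps $\cO_i(s)$ to $\cO_{i+1}(s+1)$.
\item[(iii)] On functions supported in $\cA_1$, $G$ and $\nabla G$ preserve $\cO(s)$, and $G$ maps $\cO_2(s)$ to $\cO(s)$ with a loss of two orders.
\end{itemize}
\end{lemma}

\begin{proof}
For (i) and (ii) use $Z_2\int_t^\infty f=\int_t^\infty(Z_2-1)f$ and $\p_t=t^{-1}(\p_z-Z_2)$. In (iii), multiplying by $\rho_2$, we may take the $f_j$ supported in $\cA_2$. Operators of negative order are bounded on $L^\infty$, so \eqref{comm} settles everything except $G\p_z^2f_2$. For this term write $\p_z^2f_2=\Delta(f_2/g^{zz})+\p_zh_1+h_0$, where $h_0,h_1$ involve only $f_2,\p_\theta f_2,\p_\theta^2f_2$. Then $G\p_z^2f_2=f_2/g^{zz}+G(\p_zh_1+h_0)$.
\end{proof}

Let $\kappa_0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $T\ge1$ and $\tau\in[0,1]$ put $\kappa(t)=\tau\kappa_0(t/T)$. Each $Z^a\kappa$, and $\jt\kappa'$, is bounded independently of $T$ and $\tau$.

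\begin{definition}
Let $Q$ be smooth, supported in $\{\rho_1=1\}$, with $\overline Q=0$. The \emph{truncated flow} with profile $Q$ is the solution on $[0,\infty)\times M$ of
\begin{equation}\label{trunc}
Dq=0,\qquad D=\p_t+(\bar u+\nabla^\perp\Psi)\cdot\nabla,\qquad \Psi=\kappa\psi,\quad\psi=Gq,
\end{equation}
which equals $Q(\theta-te^z,z)$ for $t\ge2T$. We set
$$
E=\|\Lambda(\rho_2q)\|_{L^2H^{-1}},\qquad
\cN=\max_{|a|\le n,\ i\le2}\ \sup_{[0,\infty)\times\cA_3}\jt^{2-i}|\p_z^iZ^a\psi| ,
$$
and we call the flow \emph{$\e$-small} if $E\le\e$ and $\cN\le\e$.
\end{definition}

The classical theory of the two-dimensional Euler equations is not affected by the factor $\kappa$. So the truncated flow exists, is smooth, and depends continuously on $(\tau,Q)$ in $C^\infty$ on bounded time intervals. For $t\ge2T$ we have $q=-e^{-z}\p_\theta^{-1}\p_tq$. Lemma~\ref{calc} then gives $q,\p_tq\in\cO_1(1)\cap\cO_2(2)$, hence $\psi,\p_t\psi\in\cO(2)$, $\psi_z\in\cO(1)$ and $\psi_{zz}\in\cO(0)$, to every order. On $t\ge 2T$ the constants are bounded by $C^k$ norms of $Q$. Therefore $E$ and $\cN$ are finite and continuous in $(\tau,Q)$, and the quantities which we absorb below are finite.

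In the sequel $\e$ is sufficiently small. The constants $c,C>0$ depend only on the objects fixed above, and not on $\e,T,\tau$ or on the parameters $\sigma,\delta,r$ introduced later. We write $C_T$ if they may also depend on $T$.

On $\cA$ we have $D=\p_t+U\p_\theta+V\p_z$ with $U=e^z-\Psi_z/m$ and $V=\Psi_\theta/m$. For an $\e$-small flow $|V|\le C\e\jt^{-2}$. Hence $z$ changes by at most $C\e$ along a trajectory, and $q$ is supported in $\cA_1$. On $L^2H^{-1}$ the operators $Z_1$ and $Z_2-\frac12$ generate commuting unitary groups, and $|1+k^2-(\frac12+is)^2|\ge\frac34+k^2+s^2$. With \eqref{comm} this gives
\begin{equation}\label{top}
\|Z^aq\|_{L^2H^{-1}}+\|Z^a\psi\|+\|\nabla Z^a\psi\|\le CE,\qquad|a|\le N .
\end{equation}
When at most $N$ fields $Z$ act on a product, all factors but one receive at most $N/2$ of them. Such factors are estimated by $\cN$; in particular $|Z^aq|\le C\e$ for $|a|\le n-2$.

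We shall use three identities. The first one is \eqref{trunc}:
\begin{equation}\label{I1}
e^z\p_\theta q=-\p_tq-\kappa\{\psi,q\},\qquad m\{\psi,q\}=\p_z(q\psi_\theta)-\p_\theta(q\psi_z).
\end{equation}
Next, with $\gamma^{ij}=mg^{ij}$ and summation over $i,j\in\{\theta,z\}$, we have $mq=\p_i(\gamma^{ij}\psi_j)$, so
\begin{equation}\label{I2}
mq\psi_k=\p_i(\gamma^{ij}\psi_j\psi_k)-\tfrac12\p_k(\gamma^{ij}\psi_i\psi_j)+\tfrac12(\p_k\gamma^{ij})\psi_i\psi_j .
\end{equation}
Finally we average \eqref{I1} in $\theta$, first as it is and then after multiplication by $m\psi$:
\begin{equation}\label{I3}
m\,\p_t\overline q=-\kappa\,\p_z\overline{q\psi_\theta},\qquad
me^z\,\overline{q\psi_\theta}=\p_z(\p_tX_1+Y)-\p_tX_2,
\end{equation}
where
$$
X_1=\overline{\psi\gamma^{zj}\psi_j},\qquad X_2=\tfrac12\overline{\gamma^{ij}\psi_i\psi_j},\qquad
Y=\kappa\,\overline{q\psi\psi_\theta}-\overline{\psi_t\gamma^{zj}\psi_j}.
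$$
As $\overline q=0$ for $t\ge2T$, integration in time shows that $\overline q$ is obtained by applying fixed differential operators in $z$, of order at most two, to the functions
\begin{equation}\label{mean}
\kappa X_i+\int_t^\infty\kappa'X_i\quad(i=1,2),\qquad \int_t^\infty\kappa Y .
\end{equation}

\begin{lemma}\label{gain}
For an $\e$-small flow and $|a|\le N-1$,
$$
\|\jt^{-1}Z^aq\|+\|\jt Z^aq\|_{L^2H^{-2}}+\|\jt Z^a\psi\|\le CE .
$$
\end{lemma}

\begin{proof}
Let $S=\sum_{|a|\le N-1}\|\jt^{-1}Z^aq\|$. By \eqref{I1},
$\p_zq=Z_2q-te^zZ_1q-t\kappa\{\psi,q\}$, and
$$
\|Z^a\{\psi,q\}\|_{L^2H^{-1}}\le C\sum_{|b|\le|a|}\|Z^b(q\nabla\psi)\|\le C\e(E+S).
$$
The $L^2$ norm of a function is bounded by the $H^{-1}$ norms of the function and its gradient. So $S\le CE+C\e S$, which is the first bound.

For the second, $t\p_tZ^aq=(\p_z-Z_2)Z^aq$ has norm at most $CE$ in $L^2H^{-2}$. So does $tZ^a\{\psi,q\}$, by \eqref{I2} and $\|tZ^b(\nabla\psi\otimes\nabla\psi)\|\le C\e E$. Thus \eqref{I1} gives the bound for $q-\overline q$. Using $t\psi_t=\psi_z-Z_2\psi$ and the first bound, we find
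$$
\|tZ^aX_i\|+\|t^2Z^aY\|\le C\e E .
$$
Hardy's inequality $\|t\int_t^\infty f\|\le C\|t^2f\|$, applied to \eqref{mean}, gives the bound for $\overline q$. The third bound follows from the second and \eqref{comm}.
\end{proof}

The \emph{label} $\ell=(\alpha,\beta)$ of a particle is defined by $D\ell=0$ and $\ell=\ell_0:=(\theta-te^z,z)$ for $t\ge2T$. We only consider particles with labels in $\cA_2$. They stay in the interior of $\cA_3$, and cover a fixed neighborhood of $\cA_1$ at each time. The map $\ell(t,\cdot)$ preserves area and $q=Q\circ\ell$.

\begin{lemma}\label{labels}
For an $\e$-small flow,
\begin{align*}
|tZ^a\psi|&\le CE&&\text{if }|a|\le N-3,\\
|Z^a\ell|&\le C&&\text{if }1\le|a|\le N-4,\\
|Z^a(\ell-\ell_0)|&\le C\cN\jt^{-1}&&\text{if }|a|\le1 .
\end{align*}
\end{lemma}

\begin{proof}
We work in the coordinates $(p,\theta,z)$. By Lemma~\ref{gain} and \eqref{top}, $\jt\psi$ and $\p_p(t\psi)$ have norm at most $CE$ in $L^2_pH^{N-1}$. By Sobolev's embedding, $t\psi$ has norm at most $CE$ in $L^\infty_pC^{N-3}$, and $\psi$ in $L^1_pC^{N-3}$.

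We have $Dp=e^z(1+tV)$ and $D(\theta-p)=-(Z_2\Psi+tD\Psi)/m$. So $\vartheta=\theta-p+t\Psi/m$ satisfies
$$
D\vartheta=(\Psi-Z_2\Psi)/m+t\Psi V\,(1/m)' .
$$
At fixed $p$, the map $(\theta,z)\mapsto(\vartheta,z)$ is close in $C^{N-3}$ to a rotation. In the new variables the trajectories solve
$$
\frac d{dp}(\vartheta,z)=\frac{(D\vartheta,V)}{e^z(1+tV)},
$$
and $\ell$ is their limit as $p\to\infty$. The right side has norm at most $CE$ in $L^1_pC^{N-4}$, and at most $C\cN(1+p)^{-2}$ in $C^1$. Gronwall's lemma gives the last two bounds.
\end{proof}

\begin{prop}\label{decay}
For an $\e$-small flow with $\|Q\|_{C^{N-7}}\le1$, let $\nu=E+\|Q\|_{C^{N-7}}$. Then $\cN\le C\nu$, and $|\nabla\psi|\le C\nu\jt^{-2}$ outside $\cA_3$.
\end{prop}

\begin{proof}
By Lemma~\ref{labels}, $|Z^aq|\le C\nu$ for $|a|\le N-7$. Then \eqref{comm} and the equation $\Delta\psi=q$ bound $Z^a\psi$ and its first two spatial derivatives by $C\nu$ for $|a|\le N-8$. This suffices for $t\le1$.

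For $t\ge1$ we use Lemma~\ref{calc} with constant $\nu$. We start at order $N-8$ and lose fewer than twelve orders, so we end above $n$. Initially $q,\nabla\psi,\nabla^2\psi\in\cO(0)$ and, by Lemma~\ref{labels}, $\psi\in\cO(1)$. Estimating one factor by $\cN$ we also have $\nabla\psi\otimes\nabla\psi\in\cO(1)$.

Now $q\psi_\theta\in\cO(1)$, and $q\psi_z\in\cO_1(1)$ by \eqref{I2}. So \eqref{I1} gives $q-\overline q\in\cO_1(1)$. Moreover $X_2\in\cO(1)$ and
$$
\p_tX_1+Y=\overline{\psi\gamma^{zj}\p_t\psi_j}+\kappa\,\overline{q\psi\psi_\theta}\in\cO(2),
$$
so \eqref{I3} gives $\p_t\overline q\in\cO_2(2)$. Hence $\p_tq\in\cO_2(2)$, $\p_t\psi\in\cO(2)$ and $\psi_z=Z_2\psi+t\p_t\psi\in\cO(1)$.

It follows that $\nabla\psi\otimes\nabla\psi\in\cO(2)$, so $q-\overline q\in\cO_2(2)$ by \eqref{I1} and \eqref{I2}. Also $X_i\in\cO(2)$ and $Y\in\cO(3)$; in the cubic term one of the two factors $\psi,\psi_\theta$ is estimated by $\cN$. By \eqref{mean}, $\overline q\in\cO_2(2)$. Thus $q\in\cO_2(2)$ and $\psi\in\cO(2)$. The bound outside $\cA_3$ follows from the smoothness of the kernel of $G$.
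\end{proof}

\section{The energy of balanced flows}\label{S3}

It remains to estimate $E$. For an $\e$-small flow we define
$$
\phi=G\Lambda q,\qquad D\chi_0=\phi,\quad\chi_0|_{t=0}=0 .
$$
Since $\phi=O(t^{-2})$ for large $t$, the function $\chi_0$ has a limit $\lambda(\ell)$ along each trajectory. By \eqref{comm} and Lemma~\ref{gain},
\begin{equation}\label{phi}
\|\jt(\Lambda\psi-\phi)\|+\|\jt(\Lambda\Psi-\kappa\phi)\|\le CE .
\end{equation}
Double integrals are taken with respect to $dx\,dt$. If $F$ is supported in $\cA_2$, then $\jt^{-1}Z^a(F\circ\ell)$ has norm at most $C\|F\|_{H^1}$ for $|a|\le1$. Integrating one $Z$ by parts, which produces no boundary term, and using Lemma~\ref{gain}, we obtain
\begin{equation}\label{dual}
\Big|\iint\Lambda\Psi\,F\circ\ell\Big|+\Big|\iint\phi\,F\circ\ell\Big|\le CE\|F\|_{H^1},
\quad\text{so}\quad \|\rho_2m\lambda\|_{H^{-1}}\le CE .
\end{equation}

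We now couple the profile to $\lambda$. Write $I_0=[z_-,z_+]$ and let $\zeta(z)$ be equal to $\exp\big(-1/((z-z_-)(z_+-z))\big)$ inside $I_0$ and to $0$ outside. It satisfies
\begin{equation}\label{zeta}
|\zeta^{(i)}|\le C_i\zeta^{0.99},\qquad \zeta(z+s)\le C(\zeta(z)+|s|^3)\quad\text{for }|s|\le1 .
\end{equation}
(For the second inequality, distinguish whether $z+s$ is within $2|s|^{1/2}$ of $z_\pm$.) Let $L=1-\p_\theta^2-\p_z^2$ on $\TT\times\RR$. Let $J$ be the convolution with a standard even mollifier $\varrho_r$ of small radius $r$. Let $\cH$ be the space of $w\in H^{N-1}(\TT\times\RR)$ with $\overline w=0$.

\begin{definition}
Let $0<\sigma\le\e$ and $0<\delta\le1$. To $(\tau,w)\in[0,1]\times\cH$ we associate the truncated flow with profile
\begin{equation}\label{Q}
Q=\tau\sigma Q_*+\delta J(\zeta^2L^2w).
\end{equation}
If it is $\e$-small we put
$$
\cK(\tau,w)=L^{-N/2}J\big(\rho_2m(\lambda-\overline\lambda)\big).
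$$
We call the flow \emph{balanced} if, in addition, $\|w\|_\cH\le\e$ and $w=\cK(\tau,w)$.
\end{definition}

In the rest of this section the flow is balanced. Then $w$ is smooth, and we set
$$
W=\sum_{|a|\le N+2}\|\zeta\p^aw\|_{L^2},\qquad H=E+W,\qquad \eta=\zeta+r^3\rho_1,\qquad\tilde\lambda=m^{-1}L^{N/2}w .
$$
By \eqref{dual}, and because $J$ maps $H^{-1}$ to $H^2$ with norm at most $Cr^{-3}$,
\begin{equation}\label{wbound}
\|w\|_\cH\le CE,\qquad\sum_{|a|\le2}\|\eta\,\p^a\tilde\lambda\|_{L^2}\le CH .
\end{equation}
Sobolev's embedding and \eqref{zeta} give
\begin{equation}\label{Qweight}
|Q|\le C\e\eta^2,\qquad|\p^bQ|\le C\e\eta\quad\text{for }|b|\le N-7 .
\end{equation}
As a function of $(t,x)$, $\eta$ will mean $\eta(\beta)$, so that $D\eta=0$.

The definitions of $D$ and $Z_2$ give $(1+tV)\p_z=Z_2+tD-tUZ_1$. Hence, for all $f$ and $h$,
\begin{equation}\label{null}
\{f,h\}=\frac{Z_1f\,(Z_2h+tDh)-(Z_2f+tDf)\,Z_1h}{m(1+tV)} .
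\end{equation}
Applying $Z^a$ to $e^{-z}Dq=0$ we get
\begin{equation}\label{jets}
DZ^aq=\sum_{a'+b\le a,\ b\ne a}c^a_{a'b}(z)\{Z^{a'}\Psi,Z^bq\},\qquad c^a_{a0}=-1,
\end{equation}
with fixed smooth coefficients. From \eqref{Qweight}, \eqref{jets}, Lemma~\ref{labels} and the expression for $\p_z$ we deduce, for $|b|\le n-1$,
\begin{equation}\label{low}
\begin{gathered}
|q|\le C\e\eta^2,\qquad |Z^bq|+\jt^{-1}|\p_zZ^bq|+\jt|DZ^bq|\le C\e\eta,\\
|\eta_z|+\jt|\eta_\theta|\le C .
\end{gathered}
\end{equation}

Let $\cS(s)$ be the class of functions such that $|Z^a\p_z^if|\le C\e\jt^{i-s}$ for $|a|\le2$ and $i\le1$. Clearly $\cS(s)\cS(s')\subset\cS(s+s')$.

\begin{lemma}\label{normal}
There is a function $q_\Lambda$, supported in the support of $q$ and equal to $\Lambda q$ for $t\ge2T$, such that $\|q_\Lambda-\Lambda q\|_{L^2H^{-1}}\le C\e E$ and
$$
Dq_\Lambda=\sum_{|a|\le N}R_aZ^aq+\Phi,\qquad
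\Phi=-\{\Lambda\Psi,q\}+\sum_{|a|\le N,\ |b|\le N/2}c_{ab}\{Z^a\Psi,Z^bq\}.
$$
Here $R_a\in\cS(2)$. Each $c_{ab}$ is the sum of an element of $\cS(1)$ and of a fixed smooth function of $z$, which is zero when $|a|=N$.
\end{lemma}

\begin{proof}
Consider a term $c(z)\{f,h\}$ of \eqref{jets} with $f=Z^{a'}\Psi$ and $|a'|\le N/2$. Put $\mu=c/(m(1+tV))$. Since $tD=\p_z-Z_2+tU\p_\theta+tV\p_z$, the bound on $\cN$ shows that $f$, $Z_if$ and $fD(t\mu)$ belong to $\cS(2)$, and that $tDf\in\cS(1)$. By \eqref{null},
$$
c\{f,h\}=t\mu Z_1f\,Dh-D(t\mu f)\,Z_1h+R'Z_1h+R''Z_2h,\qquad R',R''\in\cS(2).
$$
Here $h=Z^bq$ with $|b|\le N-1$. So the vector $\mathbf q=(Z^aq)_{|a|\le N}$ solves
$$
D\mathbf q=K_1D\mathbf q+(DK_2)\mathbf q+K_3\mathbf q+\mathbf F,
$$
where the matrices $K_1,K_2,DK_2$ have entries in $\cS(1)$ and $K_3$ in $\cS(2)$. They all vanish for $t\ge2T$. The vector $\mathbf F$ collects the terms of \eqref{jets} with $|a'|>N/2$. The matrix $K_4=(1-K_2)(1-K_1)^{-1}-1$ has entries in $\cS(1)$, and
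$$
D\big((1-K_2)\mathbf q\big)=\big(K_4DK_2+(1+K_4)K_3\big)\mathbf q+(1+K_4)\mathbf F .
$$
We take for $q_\Lambda$ the combination of the components of $(1-K_2)\mathbf q$ with the constant coefficients of $\Lambda$. Multiplication by an element of $\cS(1)$ has norm at most $C\e$ on $H^{-1}$, which gives the stated bound.
\end{proof}

For a function $\chi$ let $A=\chi_\theta$ and $B=\chi_z$. Then
\begin{equation}\label{AB}
DA=(D\chi)_\theta-U_\theta A-V_\theta B,\qquad DB=(D\chi)_z-U_zA-V_zB,
\end{equation}
and
\begin{equation}\label{UV}
|U_z-e^z|+\jt(|U_\theta|+|V_z|)+\jt^2|V_\theta|\le C\e .
\end{equation}
Hardy's inequality along the trajectories reads
\begin{equation}\label{Hardy}
\|\jt^{-i-1}f\|\le C\big(\|f(0)\|_{L^2}+\|\jt^{-i}Df\|\big),\qquad i=0,1,
\end{equation}
the norms being restricted to the particles with labels in $\cA_2$. We apply it to $\chi_0$ and its two derivatives, which vanish at $t=0$. After absorbing the terms containing $\e$ we find
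\begin{equation}\label{weak}
\|\jt^{-1}\chi_0\|+\|\jt^{-1}\p_\theta\chi_0\|+\|\jt^{-2}\p_z\chi_0\|\le CE .
\end{equation}
For balanced flows, one power of $t$ can be gained after subtracting a function of the label. This is where the twist is essential.

\begin{lemma}\label{strong}
If $r$ is small enough, depending on $T$, there is a smooth function $\xi$, defined on the particles with labels in $\cA_1$ and vanishing at $t=0$, such that $\tilde\phi=D\xi$ satisfies
\begin{equation}\label{moll}
\|\tilde\phi\|+\|\nabla\tilde\phi\|\le CE,\qquad\|\xi-\chi_0\|_{L^2(t\le2T)}\le C_TrE .
\end{equation}
Moreover $\chi=\xi-\tilde\lambda\circ\ell$ and its derivatives $A=\chi_\theta$, $B=\chi_z$ satisfy
\begin{equation}\label{strongH}
\|\eta\nabla\chi(0)\|_{L^2}+\|\eta A\|+\|\eta DB\|+\|\eta\jt^{-1}B\|+\|\eta\jt^{-1}\chi\|\le CH .
\end{equation}
\end{lemma}

\begin{proof}
In the variables $(t,\alpha,\beta)$ we set
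$$
\xi(t,\alpha,\beta)=\int\varrho_r(s)\,\frac{m(\beta+s_2)}{m(\beta)}\,\chi_0(te^{-s_2},\alpha+s_1,\beta+s_2)\,ds .
$$
Then $\tilde\phi$ is the same average of $e^{-s_2}\phi$. For $t\ge4T$ the substitution under the integral is, in the original variables, $(t,\theta,z)\mapsto(te^{-s_2},\theta+s_1,z+s_2)$. For $t\le 8T$ the maps $\ell$ and $\ell^{-1}$ are bounded in $C^2$ by $C_T$, since $\|Q\|_{C^3}\le C$. So for $t\le4T$ the spatial differential of the substitution is within $C_Tr$ of the identity. Also $\nabla\beta$ is bounded. This proves the first part of \eqref{moll}. The second holds because $\chi_0$ has norm at most $C_TE$ in $H^1([0,4T]\times\cA_2)$.

We have $\chi(0)=-\tilde\lambda\circ\ell(0)$, so the initial values are controlled by \eqref{wbound}. Then \eqref{AB}--\eqref{Hardy} give
\begin{equation}\label{Bb}
\|\eta\jt^{-1}\chi\|+\|\eta\jt^{-1}B\|+\|\eta DB\|\le C(H+\|\eta A\|).
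\end{equation}
As $t\to\infty$, $\xi$ tends to $m^{-1}J(m\lambda)$. Since $w=\cK(\tau,w)$, the limit of $\chi$ is $m^{-1}J(m\overline\lambda)$, which does not depend on $\alpha$. For large $t$ we have $\tilde\phi_\theta=O(t^{-2})$ and $\tilde\phi_z=O(t^{-1})$. Thus $A=O(t^{-1})$, $B=O(\log t)$ and $AB\to0$.

By \eqref{AB} and \eqref{UV}, with integrals in $d\theta\,dz$,
$$
\frac d{dt}\int\eta^2AB=\int\eta^2\big(\tilde\phi_\theta B+\tilde\phi_zA-e^zA^2\big)+O(\e)\int\eta^2\big(A^2+\jt^{-2}B^2\big).
$$
Since $A_z=B_\theta$, integration by parts gives
$$
\int\eta^2\tilde\phi_\theta B=\int\eta^2\tilde\phi_zA+2\int\eta\tilde\phi\,(\eta_zA-\eta_\theta B).
$$
We integrate in time and use \eqref{low} and \eqref{Bb}:
$$
c\|\eta A\|^2\le CH^2+CH\|\eta A\|+C\e\|\eta A\|^2 .
$$
Hence $\|\eta A\|\le CH$, and \eqref{Bb} completes the proof.
\end{proof}

\begin{prop}\label{energy}
Let $\delta$ be small, then $\e$ small depending on $\delta$, and $r$ small depending on $T$ and $\e$. Every balanced flow satisfies
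$$
E+\cN+\|w\|_\cH\le C\sigma .
$$
\end{prop}

\begin{proof}
We have $cE^2\le-\iint\phi\,\Lambda q$. For $t\ge2T$, $q_\Lambda=(L^{N/2}Q)\circ\ell$. We replace $\Lambda q$ by $q_\Lambda$, write $\phi=D\chi_0$ and integrate by parts:
$$
cE^2+\int\lambda\,L^{N/2}Q\,dx\le C\e E^2+\iint\chi_0\,Dq_\Lambda .
$$
By \eqref{weak}, $\chi_0R_a$ has norm at most $C\e E$ in $L^2H^1$ near $\cA_1$. So the terms $R_aZ^aq$ contribute at most $C\e E^2$. The function $\Phi$ vanishes for $t\ge2T$ and $\|\Phi\|\le C_TE$. By \eqref{moll}, if $C_Tr\le\e$,
\begin{equation}\label{En}
cE^2+\int\lambda\,L^{N/2}Q\,dx\le C\e E^2+\iint\xi\,\Phi .
\end{equation}

We claim that $|\iint\xi\Phi|\le C\e H^2$. Since $Z_2\chi=B-t(\tilde\phi-UA-VB)$, estimates \eqref{strongH} and \eqref{wbound} give
$$
\|\eta\jt^{-1}Z^a\chi\|+\|\eta\jt^{-1}Z^a\xi\|\le CH,\qquad|a|\le1 .
$$
Let $h=Z^bq$ with $|b|\le N/2$. By \eqref{null} and \eqref{low},
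\begin{equation}\label{br}
\|\jt^{-1}\{h,\chi\}\|+\|\jt^{-1}\{h,\xi\}\|\le C\e H .
\end{equation}
By \eqref{low}, the function $\{h,c_{ab}\}$ and its first $Z$-derivatives are bounded by $C\e\eta$. For $f=Z^a\Psi$ we write
$$
\iint\xi\,c_{ab}\{f,h\}=\iint f\,c_{ab}\{h,\xi\}+\iint f\,\xi\,\{h,c_{ab}\}.
$$
If $|a|\le N-1$, then $\|\jt f\|\le CE$ by Lemma~\ref{gain}, and both terms are at most $C\e EH$. If $|a|=N$, the first term has the same bound because $|c_{ab}|\le C\e\jt^{-1}$. In the second we integrate one $Z$ by parts and use Lemma~\ref{gain} again.

There remains the main term $\iint\xi\{\Lambda\Psi,q\}=\iint\Lambda\Psi\{q,\xi\}$, in which we substitute $\xi=\chi+\tilde\lambda\circ\ell$. We have $\{q,\tilde\lambda\circ\ell\}=\{Q,\tilde\lambda\}\circ\ell$, and $\|\{Q,\tilde\lambda\}\|_{H^1}\le C\e H$ by \eqref{wbound} and \eqref{Qweight}. So \eqref{dual} bounds this part by $C\e EH$. In the part containing $\chi$, \eqref{phi} and \eqref{br} allow us to replace $\Lambda\Psi$ by $\kappa\phi$. We may then replace $\phi$ by $\tilde\phi$. Indeed $D\{q,\chi\}=\{q,\tilde\phi\}$, so
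$$
\Big|\iint\kappa(\phi-\tilde\phi)\{q,\chi\}\Big|
=\Big|\iint(\chi_0-\xi)\big(\kappa'\{q,\chi\}+\kappa\{q,\tilde\phi\}\big)\Big|\le C_TrH^2 .
$$
Finally, by \eqref{AB},
$$
\iint\kappa\tilde\phi\{q,\chi\}=\iint\kappa q\{\chi,\tilde\phi\}
=\iint\frac{\kappa q}m\big(A\tilde\phi_z-B\,DA-U_\theta AB-V_\theta B^2\big).
$$
Since $Dq=0$,
$$
-\iint\frac{\kappa q}mB\,DA=\int\frac{\kappa q}mAB\,dx\Big|_{t=0}+\iint qA\,D\Big(\frac\kappa mB\Big).
$$
As $|q|\le C\e\eta^2$, all these terms are at most $C\e H^2$ by \eqref{UV} and \eqref{strongH}. The claim is proved.

We turn to the left side of \eqref{En}. By \eqref{Q}, \eqref{dual} and $w=\cK(\tau,w)$,
$$
\int\lambda\,L^{N/2}Q\,dx\ge-C\sigma E+\delta\int\zeta^2\,L^Nw\,L^2w\,d\theta\,dz .
$$
Put $(s_0,s_1,s_2,s_3)=(0,\frac12,\frac45,1)$ and $W_i=\sum_{|a|\le N-1+i}\|\zeta^{s_i}\p^aw\|_{L^2}$. Then $W_3=W$ and $W_0\le CE$. Because $2s_i-0.01\ge s_{i-1}+s_{i+1}$, one integration by parts and \eqref{zeta} give $W_i^2\le CW_{i-1}W_{i+1}$ for $i=1,2$. Hence $W_2\le CE^{1/3}W^{2/3}$.

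Repeated integration by parts turns the last integral into $\int\zeta^2|\nabla^{N+2}w|^2$ plus terms $\int e_{ab}\,\p^aw\,\p^bw$ with $|a|\le N+2$ and $|b|\le N+1$. Each $e_{ab}$ is a multiple of $\zeta^2$ or of one of its derivatives, so $|e_{ab}|\le C\zeta^{9/5}$. The integral is therefore at least $cW^2-CWW_2\ge\frac c2W^2-CE^2$. Altogether
$$
cE^2+c\delta W^2\le C\sigma E+C\delta E^2+C\e(E^2+W^2).
$$
For small $\delta$, and $\e$ small compared with $\delta$, this yields $E\le C\sigma$. The other two bounds follow from \eqref{wbound}, \eqref{Q} and Proposition~\ref{decay}.
\end{proof}

\section{Existence of scattering flows}\label{S4}

We now produce balanced flows and remove the truncation.

\begin{thm}\label{main}
Let $M$ be a compact smooth planar domain with any smooth metric, $\bar u$ a flow of constant vorticity on $M$, and $\cA$ a twisting annulus for $\bar u$. Let $k\ge2$, $Q_*\in C_c^\infty(\cA)$ with $\overline{Q_*}=0$, and $\delta_0>0$. There exist $C,\sigma_0>0$ such that, for each $0<\sigma\le\sigma_0$, equations \eqref{Euler} have a scattering flow $u$ with vorticity $\omega$ of class $C^k$, whose profile satisfies
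$$
\|Q-\sigma Q_*\|_{C^k}\le\delta_0\sigma .
$$
On $[0,\infty)\times M$,
$$
|\omega-\bar\omega-Q(\theta-te^z,z)|\le\frac{C\sigma^2}{1+t},\qquad
|u-\bar u|\le\frac{C\sigma}{1+t},\qquad
|u\cdot\bar u^\perp|\le\frac{C\sigma}{(1+t)^2}.
$$
\end{thm}

\begin{proof}
Take $N\ge\max(60,k+10)$ even. Choose $\delta$ and $\e$ as in Proposition~\ref{energy}, and $\sigma_0\le\e$ so small that the bound $C\sigma$ in that proposition is less than $\e$. These choices do not depend on $T$. Fix $T$ and a corresponding $r$.

Let $\mathcal U$ be the set of $(\tau,w)\in[0,1]\times\cH$ for which $\|w\|_\cH$, $E$ and $\cN$ are all less than $\e$. Because of $J$, the profile \eqref{Q} depends continuously on $(\tau,w)$ in $C^\infty$. So $\mathcal U$ is bounded and relatively open, and $\cK$ is defined and continuous on its closure. The map $\cK$ is compact, by \eqref{dual} and the factor $J$. By Proposition~\ref{energy}, the equation $w=\cK(\tau,w)$ has no solution on the relative boundary of $\mathcal U$. Hence the Leray--Schauder degree of $w\mapsto w-\cK(\tau,w)$ on the slice $\mathcal U_\tau$ does not depend on $\tau$ (see \cite{De}).

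For $\tau=0$ we have $\kappa=0$, so $\cK(0,\cdot)$ is linear, and $\mathcal U_0$ is a bounded convex neighborhood of $0$. There is no fixed point on its boundary, so $1$ is not an eigenvalue and the degree is $\pm1$. Therefore a balanced flow $q_T$ exists for $\tau=1$. It solves the Euler equations on $[0,T]$.

By \eqref{Q} and Proposition~\ref{energy}, its profile satisfies $\|Q_T-\sigma Q_*\|_{C^{N-7}}\le C\delta\sigma$. We may have chosen $\delta$ with $C\delta\le\delta_0$. At $t=0$ the fields $Z_i$ are the spatial derivatives, so Lemma~\ref{labels} gives
$$
\|q_T(0)\|_{C^{N-7}}\le C\sigma,\qquad|q_T-Q_T\circ\ell_0|\le C\sigma^2\jt^{-1}.
$$
The bound $\cN\le C\sigma$ and Proposition~\ref{decay} give, on all of $M$,
$$
|\nabla\psi_T|\le C\sigma\jt^{-1},\qquad|\bar u\cdot\nabla\psi_T|\le C\sigma\jt^{-2}.
$$
Along a sequence $T\to\infty$, both $Q_T$ and $q_T(0)$ converge in $C^{N-8}$. By the continuous dependence of solutions of \eqref{Euler} on their data, $q_T$ converges uniformly on bounded time intervals to a global solution of class $C^k$. All the estimates pass to the limit.
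\end{proof}

\section{Constructing non-compact orbits on a prescribed surface}\label{S5}

To apply Theorem~\ref{main} on a given $M$ we need one flow of constant vorticity with a twisting annulus. Let $\psi_1$ solve $\Delta\psi_1=1$ with $\psi_1=0$ on $\p M$. A simply connected $M$ is called \emph{isochronous} if the flow of $\nabla^\perp\psi_1$ is periodic in time. Euclidean ellipses are examples.

\begin{prop}\label{twist}
If $M$ is multiply connected, or simply connected and not isochronous, then some flow of vorticity $1$ on $M$ has a twisting annulus.
\end{prop}

\begin{proof}
Let $\bar u$ have vorticity $1$ and no twisting annulus, and let $g_t$ be its flow. We first show that $g_t$ is periodic. The set $O$ of interior points lying on non-constant closed streamlines is open. It is not empty, by Sard's theorem applied to the stream function. By assumption the period is a constant $t_1$ on a component $O_1$ of $O$. On the closure of $O_1$, the map $g_{t_1}$ and its differential are the identity.

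Let $x$ be an interior point of $M$ in this closure. If $\bar u(x)\ne0$, then $x\in O$ and so $x\in O_1$. If $\bar u(x)=0$, then $\exp(t_1\nabla\bar u(x))$ is the identity. The traceless matrix $\nabla\bar u(x)$ is not zero, because the vorticity is $1$. So its eigenvalues are imaginary and non-zero, and $x$ is a non-degenerate zero. Such zeros form a countable set, whose complement in the interior of $M$ is connected. The set $O_1$ is open and closed in this complement. It is thus dense in $M$, and $g_{t_1}$ is the identity.

For simply connected $M$ this proves the statement. Otherwise let $\psi_2$ be harmonic, equal to $0$ on the outer boundary and to $1$ on the other components. Let $x_0$ be a point of the outer boundary. By Hopf's lemma $\nabla\psi_2(x_0)\ne0$, so $\bar u=\nabla^\perp(\psi_1+s\psi_2)$ vanishes at $x_0$ for some $s\in\RR$. If its flow were periodic, the eigenvalues of $\nabla\bar u(x_0)$ would again be imaginary and non-zero. But the tangent to $\p M$ at $x_0$ is a real eigenvector. So this $\bar u$ has a twisting annulus.
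\end{proof}

\begin{cor}\label{noncompact}
Let $M$ be a compact connected oriented smooth Riemannian surface of genus zero with non-empty boundary, which is not an isochronous disc. For every $k$ there is a solution of \eqref{Euler} on $M$ with vorticity of class $C^k$ whose orbit $\{\omega(t):t\ge0\}$ is not precompact in $L^2$. Its vorticity converges weakly to a limit of strictly smaller $L^2$ norm.
\end{cor}

\begin{proof}
The surface $M$ is diffeomorphic to a planar domain. Take $\bar u$ and $\cA$ from Proposition~\ref{twist}, and apply Theorem~\ref{main} with $Q_*\neq0$ and $\delta_0<\|Q_*\|_{L^\infty}$. Then $Q\ne0$. By Remark~\ref{RL}, $\omega(t)$ converges weakly to $\bar\omega$, while $\|\omega(t)\|_{L^2}^2=\|\bar\omega\|_{L^2}^2+\|Q\|_{L^2}^2$ for all $t$.
\end{proof}

\end{document}
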